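\documentclass[a4paper,reqno,oneside,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the multiplicative growth of sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite set $A\subset\CC$ satisfies
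\[ |A(A+A)|\geq |A|^{2-o(1)}, \]
which is the conjectured and optimal exponent. In fact, for almost every $a\in A$, multiplication by the single translate $A+a$ enlarges every subset of $\CC^\times$ of polynomial size by a factor $|A|^{1-o(1)}$. This also gives the sharp exponents for products of sumsets and of difference sets. The proof combines a version of Freiman's lemma for large doubling constants with an argument involving heights.
\end{abstract}
\maketitle

\section{Introduction}

Growth in a torsion-free abelian group is closely tied to dimension. By Freiman's lemma, a set of dimension $d$ has doubling constant at least $d/2$. Green and Tao \cite{GT} showed that a set containing a $d$-dimensional parallelepiped has doubling exponential in $d$, and Lim, Mudgal, Pohoata and Shao \cite{LMPS} found the exact constant. The weak polynomial Freiman--Ruzsa theorem \cite{GMT,GGMT} goes further: a subset of $\Z^m$ with doubling $K\geq2$ is covered by $K^{O(1)}$ translates of a subspace of dimension $O(\log K)$.

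One reason to want such results is that, applied in $\CC^\times$, they lead to sum-product estimates; see P\'alv\"olgyi and Zhelezov \cite{PZ}. However, they lose a power of $K$. To prove a sum-product estimate with the \emph{optimal} exponent, one has to treat sets whose growth falls short of the maximum only by a factor $|A|^\eps$.

A basic problem of this kind concerns the set
\[ A(A+A)=\{a(b+c): a,b,c\in A\}. \]
It has been conjectured that $|A(A+A)|\geq|A|^{2-o(1)}$ for all finite $A\subset\R$; see Murphy, Roche-Newton and Shkredov \cite{MRS1,MRS2}. The Szemer\'edi--Trotter theorem gives the exponent $3/2$, and those papers improve it slightly. For instance, \cite{MRS2} finds $a\in A$ with $|A(A+a)|\geq|A|^{3/2+1/186-o(1)}$. Several neighbouring conjectures have recently turned out to be false. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved the sum-product conjecture over $\R$, and Roche-Newton, Schildkraut and Warren \cite{RSW} found real sets for which $AA+A$ and $A(A+1)$ have size $O(|A|^{2-c})$ with $c>0$.

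Our main result shows that the conjecture for $A(A+A)$ is true. Throughout, implied constants are absolute unless a subscript indicates otherwise.

\begin{theorem}\label{thm:main}
Let $A,B\subset\CC$ and $C\subset\CC^\times$ have at most $N$ elements each, with $|A|,|B|\geq2$. Then
\[ |C(A+B)|\geq |C|\min(|A|,|B|)\exp\bigl(-O((\log N)^{2/3})\bigr). \]
In particular, $|A(A+A)|$ and $|A(A-A)|$ are at least $|A|^{2-o(1)}$.
\end{theorem}

When $B=\pm A$, a single translate of $A$ suffices, and the same translate works for all $C$ at once.

\begin{theorem}\label{thm:pinned}
Let $N\geq2$ and $K\geq1$, let $A\subset\CC$ have at most $N$ elements, and fix a sign $\pm$. Then all but at most $K\exp(O((\log N)^{2/3}))$ elements $a\in A$ satisfy
\[ |C(A\pm a)|>K|C|\qquad\text{for every } C\subset\CC^\times \text{ with } 1\leq|C|\leq N. \]
\end{theorem}

Some bound on $|C|$ is needed in both theorems, since every finite $D\subset\CC^\times$ admits a very large $C$ with $|CD|\leq2|C|$. As $C$ is otherwise arbitrary, the theorems can be iterated. Write $S^{(j)}$ for the $j$-fold product set of $S$.

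\begin{corollary}\label{cor:products}
Let $j\geq2$ and $0<\eps<1$, and let $A\subset\CC$ be finite and sufficiently large in terms of $j$ and $\eps$.
\begin{enumerate}
\item If $S=A+A$ or $S=A-A$, then $|S^{(j)}|\geq|S||A|^{j-1-\eps}$. In particular, $|SS|\geq|S|^{3/2-\eps}$.
\item All but at most $|A|^{1-\eps/(3j)}$ elements $a\in A$ satisfy $|A(A\pm a)|\geq|A|^{2-\eps}$ and $|(A\pm a)^{(j)}|\geq|A|^{j-\eps}$.
\end{enumerate}
\end{corollary}

These exponents are sharp, as shown by the examples
\begin{align}
A&=\{1,2,\dots,n\},\label{ex:ap}\\
A&=\{2,4,\dots,2^n\}.\label{ex:gp}
\end{align}
In \eqref{ex:ap} we have $|A(A+A)|\leq2n^2$, and the $j$-fold products above have size $O_j(n^j)$. In \eqref{ex:gp} we have $|S|\asymp n^2$, and every element of $S$ has the form $\pm2^i(2^l\pm1)$ with $0\leq i,l\leq n$. Hence $|S^{(j)}|=O_j(n^{j+1})$.

For comparison, Shkredov \cite{Sh} proved that real difference sets satisfy $|SS|\gg|S|^{1+c}$ with a small $c>0$. For real sets, the bound $|(A-A)^{(j)}|\geq|A|^{j-o(1)}$ with $j=2$ is due to Roche-Newton and Rudnev \cite{RR}. Balog, Roche-Newton and Zhelezov \cite{BRZ} obtained the exponent $17/8$ for $j=3$, and Hanson, Roche-Newton and Senger \cite{HRS} obtained an exponent tending to infinity with $j$.

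\medskip

{\bf Proof ideas}. There are two independent steps. The first is a form of Freiman's lemma in which the number of cosets is linear in the doubling constant. The \emph{rank} of an abelian group $\Gamma$ is $\dim_\Q(\Gamma\otimes\Q)$.

\begin{theorem}\label{thm:cover}
Let $N\geq2$, and let $C,D$ be non-empty subsets of an abelian group with at most $N$ elements each. If $|C+D|\leq K|C|$, then $D$ is covered by at most $K\exp((\log N)^{2/3})$ cosets of a subgroup of rank at most $\exp(O((\log N)^{2/3}))$.
\end{theorem}

The closest results we know are the entropic theorems of Cohen \cite{Co} and Park \cite{Pa} on moderate doubling in $\mathbb F_2^n$. Our bound on the rank is much weaker than logarithmic, and this permits a short direct proof. We condition one summand on a long random sum, a device also used in \cite{GGMT,Ra}, and show that it is then mostly confined to a subspace of small dimension.

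The second step shows that translates of a set cannot all be covered efficiently in this way inside $\CC^\times$.

\begin{theorem}\label{thm:cosets}
Let $Y,Z\subset\CC$ have $n\geq2$ elements each, and let $M\geq1$ and $R\geq\exp((\log n)^{2/3})$. Suppose that each of the $2n$ sets
\[ (Y-z)\setminus\{0\}\quad(z\in Z),\qquad (Z-y)\setminus\{0\}\quad(y\in Y) \]
is covered by at most $M$ cosets of a subgroup of $\CC^\times$ of rank at most $R$. The subgroup may depend on the set. Then $n\leq MR^{O(1)}$.
\end{theorem}

Differences lying in a group of small rank were studied in \cite{RZ,AS,HRSZ} through bounds for unit equations. Those bounds are exponential in the rank, so they cannot be combined with Theorem \ref{thm:cover}. Instead we pass to a number field and study the height of a typical ratio $(x-z)/(y-z)$ whose numerator and denominator lie in the same coset. The product formula shows that this height is much smaller than the largest height in the configuration. The Szemer\'edi--Trotter theorem and Runge's method show that the two heights are comparable.

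The idea of combining the product formula with a positivity inequality at each place, applied to the fibres seen from a pinned point, comes from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. The positivity we use is that of the logarithmic energy, as in the equidistribution theorems of \cite{BR,FRL}.

\medskip

{\bf Organization of the paper}. In \S2 we prove Theorem \ref{thm:cover} and deduce the main results from Theorem \ref{thm:cosets}. In \S3 we reduce Theorem \ref{thm:cosets} to two inequalities for heights, which are proved in \S4 and \S5. Some open questions are collected in \S6.

\section{Freiman's lemma for large doubling}

In this section $V$ is a vector space over $\Q$, and all random variables take finitely many values. We write $\HH$ for Shannon entropy and $\II$ for mutual information, with natural logarithms.

\subsection*{Dimension from mutual information}
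We start with the usual edge-isoperimetric inequality for grids.

\begin{lemma}\label{lem:grid}
Let $y_1,\dots,y_d\in V$ be linearly independent, and let $P,Q\subset V$ be finite with $w=|P|+|Q|\geq1$. Then $\sum_i|(P+y_i)\cap Q|\leq\frac12w\log_2w$.
\end{lemma}

\begin{proof}
Join two points of $V\times\Q$ if they differ by one of the vectors $(y_i,1)$. The sum counts the edges inside $(P\times\{0\})\cup(Q\times\{1\})$, so it suffices to show that any $w$ points span at most $\frac12w\log_2w$ edges. Suppose they span an edge in direction $i$. Take a linear functional equal to $1$ on $(y_i,1)$ and to $0$ on the other directions, and cut the set at a value separating the ends of this edge. The two parts have sizes $1\leq w_1\leq w_2$, and the edges between them form a matching. The claim follows by induction, since $w_1\log_2w_1+w_2\log_2w_2+2w_1\leq w\log_2w$.
\end{proof}

\begin{lemma}\label{lem:subspace}
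Let $\bY,\bU$ be $V$-valued random variables such that $\bU$ and $\bY+\bU$ each take at most $\Sigma$ values. For every $\lambda>0$ there is a subspace $W$ with
\[ \dim W\leq2e^\lambda\log_2(2\Sigma)\qquad\text{and}\qquad \PP(\bY\notin W)\leq\frac{\II(\bY;\bU)+\II(\bY;\bY+\bU)}{\lambda}. \]
\end{lemma}

\begin{proof}
Let $p$ and $q$ be the laws of $\bU$ and $\bY+\bU$, and let $p_y$ be the law of $\bU$ given $\bY=y$. The quantity
\[ \theta(y)=\sum_up_y(u)\log\frac{p_y(u)^2}{p(u)q(u+y)} \]
is a sum of two relative entropies. Thus $\theta\geq0$, and $\E\theta(\bY)=\II(\bY;\bU)+\II(\bY;\bY+\bU)$. Let $W$ be the span of the values $y$ with $\theta(y)\leq\lambda$. Markov's inequality gives the second assertion.

For each such $y$, the inequalities of Jensen and Cauchy--Schwarz give
\[ e^{-\lambda}\leq\Bigl(\sum_u\sqrt{p(u)q(u+y)}\Bigr)^2\leq2\sum_u\min\bigl(p(u),q(u+y)\bigr). \]
Choose a basis $y_1,\dots,y_d$ of $W$ among these values, and put $P_s=\{p>s\}$ and $Q_s=\{q>s\}$. By Lemma \ref{lem:grid},
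\[ \frac{de^{-\lambda}}2\leq\int_0^\infty\sum_i|(P_s+y_i)\cap Q_s|\,ds\leq\log_2(2\Sigma)\int_0^\infty\frac{|P_s|+|Q_s|}2\,ds=\log_2(2\Sigma).\qedhere \]
\end{proof}

\subsection*{Conditioning on a long sum}
Put $L=\log N$ and $\tau=L^{2/3}$. Theorem \ref{thm:cover} is trivial for bounded $N$, since we can use the subgroup generated by $D$. In its proof we therefore assume that $N$ is large.

\begin{lemma}\label{lem:step}
Let $C,D\subset V$ be non-empty sets of size at most $N$ with $|C+D|\leq e^{-\tau}|C||D|$. Then there is a subspace $W$ of dimension at most $e^{O(\tau)}$ such that $D$ meets at most $(1-\tau/(4L))|D|$ cosets of $W$.
\end{lemma}

\begin{proof}
Let $\bX_i$ be uniform on $D$ and $\bY_i$ be uniform on $C$, all independent, and put
\[ \bS_m=\sum_{i\leq m}(\bX_i+\bY_i),\qquad a_m=\II(\bX_1;\bS_m),\qquad b_m=\II(\bY_1;\bS_m). \]
Both sequences lie in $[0,L]$ and are non-increasing, by data processing. Hence for some $m=4^j$ with $0\leq j\leq\tau$ we have
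\begin{equation}\label{eq:flat}
(a_m-a_{4m})+(b_m-b_{4m})\leq\kappa:=2L/\tau=2\sqrt\tau.
\end{equation}
Write $\bY=\bY_1$, $\bS=\bS_{2m}$ and $\bU=\bS_m-\bY$.

We first confine $\bY$ to a subspace depending on $\bS$. Both $\bY\to\bS_m\to\bS$ and $\bY\to\bS-\bU\to\bS$ are Markov chains. Moreover $\bS-\bU=\bY+\sum_{m<i\leq2m}(\bX_i+\bY_i)$, so $\II(\bY;\bS-\bU)\leq b_m$ by data processing. Consequently
\[ \II(\bY;\bY+\bU\mid\bS)=b_m-b_{2m}\leq\kappa,\qquad \II(\bY;\bU\mid\bS)=\II(\bY;\bS-\bU)-b_{2m}\leq\kappa. \]
Apply Lemma \ref{lem:subspace} conditionally on each event $\bS=s$, with $\lambda=16\tau$ and $\Sigma=N^{2m}$. This gives subspaces $W_s$ of dimension at most $e^{O(\tau)}$ such that
\begin{equation}\label{eq:confined}
\PP(\bY\notin W_{\bS})\leq\frac{2\kappa}{16\tau}=\frac{\tau}{4L}.
\end{equation}

Next let $(\bX,\bS')$ be a copy of $(\bX_1,\bS_{2m})$ independent of all the variables above. The variable $\bS+\bS'-\bX-\bY$ is independent of $(\bX,\bY)$, and $\bX$ is independent of $\bY$. Therefore
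\[ \II(\bX+\bY;\bS,\bS')\geq\II(\bX+\bY;\bS+\bS')=\II(\bX,\bY;\bS+\bS')\geq a_{4m}+b_{4m}. \]
Since $\II(\bX,\bY;\bS,\bS')=a_{2m}+b_{2m}$, the chain rule and \eqref{eq:flat} give
\[ \II(\bX;\bS\mid\bX+\bY)\leq\II(\bX,\bY;\bS,\bS'\mid\bX+\bY)\leq\kappa. \]
By hypothesis $\HH(\bX\mid\bX+\bY)\geq\tau$, and so $\HH(\bX\mid\bX+\bY,\bS)\geq\tau-\kappa$.

If $\bY\in W_{\bS}$, then the coset $\bX+W_{\bS}$ is determined by $\bX+\bY$ and $\bS$. Conditioning also on whether this event occurs, and using \eqref{eq:confined}, we find that
\[ \tau-\kappa\leq\log2+\E\log|D\cap(\bX+W_{\bS})|+\tau/4. \]
As $\bX$ is independent of $\bS$, some $W=W_s$ satisfies $\E\log|D\cap(\bX+W)|\geq\tau/2$. Thus a proportion at least $\tau/(2L)$ of the elements of $D$ share their coset of $W$ with another element of $D$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $G$ be the ambient group, and let $\pi\colon G\to V$ be a homomorphism. For $j\geq1$, let $C_j$ be the set of points of $V$ with at least $j$ preimages in $C$. Every point of $C_j+\pi(D)$ has at least $j$ preimages in $C+D$, so
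\[ \sum_j|C_j+\pi(D)|\leq|C+D|\leq K\sum_j|C_j|. \]
Hence some non-empty $C_j$ satisfies $|C_j+\pi(D)|\leq K|C_j|$. If $|\pi(D)|>Ke^\tau$, then Lemma \ref{lem:step} applies to $C_j$ and $\pi(D)$, and we compose $\pi$ with the quotient by $W$.

Start this process from the natural map $G\to G\otimes\Q$. Each step multiplies $|\pi(D)|$ by at most $1-\tau/(4L)$, so there are at most $4L^2/\tau$ steps. At the end $|\pi(D)|\leq Ke^\tau$, and $\ker\pi$ has rank at most $e^{O(\tau)}$.
\end{proof}

\subsection*{Deduction of the main results}
We now assume Theorem \ref{thm:cosets}. Call a set $D\subset\CC$ of size at most $N$ \emph{$K$-structured} if $|CD|\leq K|C|$ for some $C\subset\CC^\times$ with $1\leq|C|\leq N$. By Theorem \ref{thm:cover} in the group $\CC^\times$, the non-zero elements of such a set lie in at most $Ke^\tau$ cosets of a group of rank at most $e^{O(\tau)}$. Theorem \ref{thm:cosets} then gives the following, for $K\geq1$ and $|Y|=|Z|\leq N$:
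\begin{equation}\label{eq:key}
\text{if all the sets $Y-z$ and $Z-y$ are $K$-structured, then } |Y|\leq Ke^{O(\tau)}.
\end{equation}
Note that subsets and negatives of $K$-structured sets are $K$-structured.

For Theorem \ref{thm:main} we may assume $C\neq\emptyset$. Take $K=|C(A+B)|/|C|\geq1$, and apply \eqref{eq:key} to subsets $Y\subseteq A$ and $Z\subseteq-B$ of size $\min(|A|,|B|)$.

For Theorem \ref{thm:pinned}, let $Y$ be the set of $a\in A$ for which $A\pm a$ is $K$-structured, and let $Z=\mp Y$. Up to sign, each set in \eqref{eq:key} equals $Y\pm a$ for some $a\in Y$. Hence $|Y|\leq Ke^{O(\tau)}$.

For Corollary \ref{cor:products}, take $N=|A|^{2j}$. Part (1) follows by applying Theorem \ref{thm:main} with $C=S^{(i)}\setminus\{0\}$ for $1\leq i<j$, and noting that $|S|\leq|A|^2$. For part (2), apply Theorem \ref{thm:pinned} with $K=|A|^{1-\eps/(2j)}$, taking for $C$ the sets $A\setminus\{0\}$, $\{1\}$ and $(A\pm a)^{(i)}\setminus\{0\}$ for $1\leq i<j$.

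It remains to prove Theorem \ref{thm:cosets}.

\section{Preliminaries: heights and truncated logarithms}

The hypothesis of Theorem \ref{thm:cosets} passes to subsets. After replacing $n$ by $\lfloor n/2\rfloor$, we may thus assume that $Y\cap Z=\emptyset$. Put
\[ k=n/M. \]
We must show that $k\leq R^{O(1)}$, so we may assume that $k\geq R^{c_0}$ for a large absolute constant $c_0$. Since $R>2$, both $k$ and $n$ are then large.

For $z\in Z$, let $\Gamma_z$ be the group attached to $Y-z$. We say that $x,y\in Y$ lie in the same \emph{class} of $z$ if $(x-z)/(y-z)\in\Gamma_z$. Each $z$ has at most $M$ classes, and we may assume that $\Gamma_z$ is generated by these ratios. The same conventions apply with $Y$ and $Z$ interchanged.

\subsection*{Passing to a number field}
Consider the $\Q$-algebra generated by $Y\cup Z$ and the inverses of all non-zero differences of its elements. Its quotient by a maximal ideal is a number field $F$. The quotient map is injective on $Y\cup Z$, and it increases neither the ranks of our groups nor the numbers of classes. We may therefore assume that $Y,Z\subset F$.

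For each place $v$ of $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $w_v=[F_v:\Q_v]/[F:\Q]$. The Archimedean weights sum to $1$, and the product formula says that $\sum_vw_v\log|u|_v=0$ for $u\neq0$. The height $h(u)=\sum_vw_v\log^+|u|_v$ satisfies
\[ h(uu')\leq h(u)+h(u'),\qquad h(u\pm u')\leq h(u)+h(u')+\log2, \]
and $h(1/u)=h(u)=\frac12\sum_vw_v\bigl|\log|u|_v\bigr|$ for $u\neq0$; see \cite[Chapter 1]{BG}. Define
\[ H=1+\max\Bigl\{h\Bigl(\frac{u_1-u_2}{u_3-u_4}\Bigr):u_1,\dots,u_4\in Y\cup Z,\ u_3\neq u_4\Bigr\}. \]
The classes and $H$ are unchanged by an affine change of coordinate. We normalise so that $0,1\in Y\cup Z$; then all points of $Y\cup Z$ and their differences have height at most $H$. In \S3 and \S4, sums over $v$ run over the finitely many places which are Archimedean or at which one of the non-zero differences is not a unit.

A \emph{splitting} is a partition of each class of each $z\in Z$ into at most two \emph{cells}. Given a splitting, choose $y\in Y$ and $z\in Z$ uniformly and independently. Let $\nu$ be the uniform measure on the cell of $z$ containing $y$, sample $x$ from $\nu$, and put
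\[ \gamma=\frac{x-z}{y-z}\in\Gamma_z. \]
Given $z$, each of $x$ and $y$ is uniform on $Y$. Given $z$ and the cell, they are independent with law $\nu$. Also $\PP(x=y)\leq2M/n=2/k$. Let $\bar h$ be the value of $\E h(\gamma)$ for the \emph{trivial splitting}, whose cells are the classes.

\begin{proposition}\label{prop:upper}
We have $1+\bar h\ll k^{-1/12}R^2H$.
\end{proposition}

\begin{proposition}\label{prop:lower}
We have $H\leq R^{O(1)}(1+\bar h)$.
\end{proposition}

Together these give $k\leq R^{O(1)}$, which is Theorem \ref{thm:cosets}. The next lemma contains everything that Proposition \ref{prop:upper} needs about the rank.

\begin{lemma}\label{lem:auerbach}
Fix $z\in Z$.
\begin{enumerate}
\item There are numbers $\eps_{z,i,v}\in[-1,1]$, for $1\leq i\leq R$, such that every $g\in\Gamma_z$ satisfies
\[ 2h(g)\leq\sum_i\Bigl|\sum_vw_v\eps_{z,i,v}\log|g|_v\Bigr|. \]
\item Put $\sigma_v(z)=1_{v\mid\infty}+\max\bigl|\log|(x-z)/(y-z)|_v\bigr|$, the maximum being over $x,y$ in a common class of $z$. Then $\sum_vw_v\sigma_v(z)\leq3RH$.
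\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $(\log|g|_v)_v$ with $g\in\Gamma_z$ span a real space of dimension at most $R$. Give it the norm $\|\xi\|=\sum_vw_v|\xi_v|$. By Auerbach's lemma it has a basis of unit vectors $e_i$ whose dual functionals $\phi_i$ have norm $1$. By Hahn--Banach, $\phi_i(\xi)=\sum_vw_v\eps_{z,i,v}\xi_v$ with $|\eps_{z,i,v}|\leq1$; for any remaining indices $i$ we set $\eps_{z,i,v}=0$. The expansion $\xi=\sum_i\phi_i(\xi)e_i$ proves (1). It also shows that $|\xi_v|\leq2H\sum_i|e_{i,v}|$ whenever $\|\xi\|\leq2H$, which proves (2).
\end{proof}

\subsection*{Truncated logarithms}
Put $\psi_v(s)=1_{s\leq0}$ if $v$ is non-Archimedean and $\psi_v(s)=\exp(-e^{2s})$ if $v$ is Archimedean, with $\psi_v(-\infty)=1$. For $t\in\R$ and signed measures $\alpha,\beta$ on $Y\cup Z$, define
\[ \langle\alpha,\beta\rangle_{v,t}=\sum_{u,u'}\alpha(u)\beta(u')\,\psi_v(\log|u-u'|_v-t). \]
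The kernel is either the indicator of an equivalence relation or a Gaussian, so this form is positive semidefinite. Write $\|\cdot\|_{v,t}$ for its seminorm. Unit point masses have seminorm $1$.

With $u,u'$ independent and uniform on $Y\cup Z$, put
\[ m_v=1_{v\mid\infty}+\E\log^+|u|_v+\E\bigl[1_{u\neq u'}\log^+|u-u'|_v^{-1}\bigr],\qquad\text{so that}\qquad\sum_vw_vm_v\leq3H. \]
Given a parameter $\delta\in[k^{-1},k^{-1/6}]$, put $T_v=m_v/\delta$ and
\[ \Lambda_v(u)=\int_{-T_v}^{T_v}\psi_v(\log|u|_v-t)\,dt\in[0,2T_v]. \]
For $u\neq0$ we have
\begin{equation}\label{eq:g}
\Lambda_v(u)=g_v(\log|u|_v)-\log|u|_v,\qquad\text{where}\quad g_v(s)=s+\int_{-T_v}^{T_v}\psi_v(s-t)\,dt.
\end{equation}
Almost everywhere $g_v'(s)=1-\psi_v(s-T_v)+\psi_v(s+T_v)$, so $g_v$ is non-decreasing and $1$-Lipschitz. If $v$ is non-Archimedean, then $g_v$ is constant on $[-T_v,T_v]$. If $v$ is Archimedean, then $T_v\geq1/\delta$ and
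\begin{equation}\label{eq:gprime}
g_v'(s)\leq e^{2(s-T_v)}+e^{-2(s+T_v)}\ll e^{-T_v}\qquad\text{for }|s|\leq T_v/2+1.
\end{equation}
Thus $\Lambda_v$ behaves like a constant minus $\log|\cdot|_v$. The following lemma bounds the cost of the truncation.

\begin{lemma}\label{lem:trunc}
For every splitting,
\begin{align}
\sum_vw_v\,\E\bigl|\Lambda_v(y-z)-\Lambda_v(x-z)-\log|\gamma|_v\bigr|&\ll\sqrt\delta\,RH,\label{eq:trunc1}\\
\sum_vw_v\,\E\bigl[\Lambda_v(x-y)-\Lambda_v(y-z)\bigr]&\leq O\Bigl(\sqrt\delta\,RH+\frac H{\delta k}\Bigr).\label{eq:trunc2}
\end{align}
\end{lemma}

\begin{proof}
Fix $z$ and $v$, and drop the subscript $v$. Call $y\in Y$ \emph{regular} if $|y|\leq e^{T/4}$ and $|y-z|\geq e^{-T/2}$. By Markov's inequality, the first condition fails for a proportion $O(\delta)$ of $Y$. Suppose that the second fails for a proportion $\beta$. Any two such points are at distance less than $e^{-T/4}$, so Markov's inequality gives $\beta^2\leq1/n+O(\delta)\ll\delta$. These bounds also hold if $T=0$. Hence
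\begin{equation}\label{eq:regular}
\PP(y\text{ is not regular}\mid z)\ll\sqrt\delta,
\end{equation}
and likewise for $x$. Consider
\[ E_1=\bigl|g(\log|x-z|)-g(\log|y-z|)\bigr|,\qquad E_2=g(\log|x-y|)-g(\log|y-z|), \]
where we set $E_2=0$ if $x=y$. Both are always at most $\sigma_v(z)$, because $x-z=\gamma(y-z)$ and $x-y=(\gamma-1)(y-z)$.

We claim that both are at most $O(\delta)1_{v\mid\infty}$ if $x$ and $y$ are regular. Suppose first that $|z|\leq e^{T/2}$. Then $\log|x-z|$ and $\log|y-z|$ lie in $[-T/2,T/2+1_{v\mid\infty}]$, and $\log|x-y|$ is at most the right endpoint. On this interval $g$ varies by $O(Te^{-T})1_{v\mid\infty}$, and the claim follows by monotonicity. Suppose next that $|z|>e^{T/2}$. Then $|x-y|\leq|y-z|$, and $\log|x-z|$ and $\log|y-z|$ both equal $\log|z|+O(e^{-T/4})1_{v\mid\infty}$. The claim follows again.

Thus the expectations of $E_1$ and $E_2$ given $z$ are at most $O(\sqrt\delta)\sigma_v(z)$. Summing over $v$ with Lemma \ref{lem:auerbach}(2), and using \eqref{eq:g}, proves \eqref{eq:trunc1}. If $x\neq y$, then by \eqref{eq:g} and the product formula, $\sum_vw_v(\Lambda_v(x-y)-\Lambda_v(y-z))$ equals the weighted sum of the terms $E_2$. The event $x=y$ has probability at most $2/k$, and on it this sum is at most $\sum_v2w_vT_v\leq6H/\delta$. This proves \eqref{eq:trunc2}.
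\end{proof}

\section{Proof of Proposition \ref{prop:upper}}

Let $\mu$ and $\mu'$ be the uniform measures on $Y$ and $Z$, and put $\Delta=k^{-1/12}RH$. We must show that $\bar h\ll R\Delta$ and $1\ll R\Delta$.

\subsection*{The cells are equidistributed}
For any splitting we have $\E\nu=\mu$, and hence
\[ \E\bigl[\psi_v(\log|x-y|_v-t)-\psi_v(\log|y-z|_v-t)\bigr]=\E\|\nu-\mu\|_{v,t}^2+\|\mu\|_{v,t}^2-\langle\mu,\mu'\rangle_{v,t}. \]
Substitute this into \eqref{eq:trunc2} with $\delta=k^{-2/3}$. Add the corresponding inequality with $Y$ and $Z$ interchanged, and discard the non-negative variance term in the latter. We obtain
\begin{equation}\label{eq:energy}
\sum_vw_v\int_{-T_v}^{T_v}\Bigl(\E\|\nu-\mu\|_{v,t}^2+\|\mu-\mu'\|_{v,t}^2\Bigr)dt\ll k^{-1/3}RH.
\end{equation}
For the rest of this section we take $\delta=k^{-1/6}$. This shortens the intervals $[-T_v,T_v]$, so \eqref{eq:energy} remains true. The right side of \eqref{eq:trunc1} is now $\Delta$.

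Put $f_v(y,z)=\Lambda_v(y-z)-\int\Lambda_v(u-z)\,d\mu(u)$. Writing $1_z$ for the unit mass at $z$, we have
\[ \int f_v(\cdot,z)\,d\nu=\int_{-T_v}^{T_v}\langle\nu-\mu,1_z\rangle_{v,t}\,dt. \]
Since $\sum_vw_vT_v\leq3k^{1/6}H$, the Cauchy--Schwarz inequality and \eqref{eq:energy} show that every splitting satisfies
\begin{equation}\label{eq:cells}
\sum_vw_v\,\E\Bigl|\int f_v(\cdot,z)\,d\nu\Bigr|\ll\bigl(k^{1/6}H\cdot k^{-1/3}RH\bigr)^{1/2}\leq\Delta.
\end{equation}

\subsection*{Choosing the splitting}
For $1\leq i\leq R$, put
\[ f^{(i)}(y,z)=\sum_vw_v\eps_{z,i,v}f_v(y,z). \]
Split each class of each $z$ according to whether $f^{(i)}(y,z)\geq0$. There is then no cancellation in the average of $f^{(i)}$ over a cell, so \eqref{eq:cells} gives $\E|f^{(i)}(y,z)|\ll\Delta$.

This bound involves only the uniform pair $(y,z)$. We may therefore return to the trivial splitting and apply it to both $(y,z)$ and $(x,z)$. By \eqref{eq:trunc1},
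\[ \E\Bigl|\sum_vw_v\eps_{z,i,v}\log|\gamma|_v\Bigr|\leq\E\bigl|f^{(i)}(y,z)-f^{(i)}(x,z)\bigr|+O(\Delta)\ll\Delta. \]
Summing over $i$ and using Lemma \ref{lem:auerbach}(1), we conclude that
\begin{equation}\label{eq:hbar}
\bar h\ll R\Delta.
\end{equation}

\subsection*{The Archimedean places}
For the trivial splitting,
\[ \E|f_v(y,z)|\leq\E|f_v(y,z)-f_v(x,z)|+\E\Bigl|\int f_v(\cdot,z)\,d\nu\Bigr|. \]
So \eqref{eq:trunc1}, \eqref{eq:cells} and \eqref{eq:hbar} give $\sum_vw_v\E|f_v(y,z)|\ll R\Delta$. The same argument applies with $Y$ and $Z$ interchanged. Let $(y',z')$ be an independent copy of $(y,z)$, and put
\[ \eta_v=\E\bigl|\Lambda_v(y-z)-\Lambda_v(y'-z')\bigr|+\int_{-T_v}^{T_v}\|\mu-\mu'\|_{v,t}^2\,dt. \]
Changing $y$ to $y'$ and then $z$ to $z'$, and using \eqref{eq:energy}, we find that $\sum_vw_v\eta_v\ll R\Delta$. It therefore suffices to show that $\eta_v\gg1$ at every Archimedean place $v$.

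Fix such a place. By \eqref{eq:regular} and Markov's inequality for $\log^+|z|_v$, the number $\log|y-z|_v$ lies in $[-T_v/2,T_v/2]$ with probability $1-O(\sqrt\delta)$. On this interval $g_v(s)-s$ has derivative at most $-1/2$, by \eqref{eq:gprime}. Applying Markov's inequality and fixing a suitable $(y',z')$, we obtain $s_0\in[-T_v/2,T_v/2]$ with
\[ \rho:=\PP\bigl(\bigl|\log|y-z|_v-s_0\bigr|>1\bigr)\ll\eta_v+\sqrt\delta. \]
We may assume that $\rho\leq1/2$, so that half the mass of $\mu$ lies in a disc of radius $e^{s_0+1}$. Let $j\geq1$ and $t\in[s_0-j-1,s_0-j]$. The disc splits into $O(e^{2j})$ pieces of diameter at most $e^t$, so $\|\mu\|_{v,t}^2\geq ce^{-2j}$ for an absolute $c>0$. On the other hand, $\langle\mu,\mu'\rangle_{v,t}\leq\rho+\exp(-e^{2j-2})$.

Fix an absolute constant $j$ with $\exp(-e^{2j-2})\leq ce^{-2j}/4$. As $k$ is large, our range of $t$ lies in $[-T_v,T_v]$. Integrating the bound $\|\mu-\mu'\|_{v,t}^2\geq\|\mu\|_{v,t}^2-2\langle\mu,\mu'\rangle_{v,t}$ over this range gives
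\[ \eta_v\geq ce^{-2j}/2-O(\eta_v+\sqrt\delta). \]
Hence $\eta_v\gg1$. Together with \eqref{eq:hbar}, this proves Proposition \ref{prop:upper}.

\section{Proof of Proposition \ref{prop:lower}}

We use the Szemer\'edi--Trotter theorem over $\CC$, due to T\'oth \cite{To} and Zahl \cite{Za}: any $a$ points and $l$ lines in $\CC^2$ have $O(a^{2/3}l^{2/3}+a+l)$ incidences. By generic projection the same holds in $\CC^d$. In particular, for $s\geq2$, the number of lines containing at least $s$ of the points is $O(a^2/s^3+a/s)$.

Put $h_0=1+8\bar h$. We first control the heights on a positive proportion of $Z$.

\begin{lemma}\label{lem:line}
There is a set $Z'\subseteq Z$ with $|Z'|\gg n$ such that every ratio of two non-zero differences of elements of $Z'$ has height at most $R^{O(1)}h_0$.
\end{lemma}

\begin{proof}
\emph{Clusters.} In each class of each $z\in Z$, choose a point $x_0$ minimising the average of $h((x_0-z)/(y-z))$ over the points $y$ of the class. The points $y$ of the class for which this height is at most $h_0/2$ form a \emph{cluster} of $z$. Any $x,y$ in a common cluster of $z$ satisfy
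\begin{equation}\label{eq:relation}
x-z=\gamma(y-z)\qquad\text{with }h(\gamma)\leq h_0.
\end{equation}
By Markov's inequality, the clusters have total size at least $3n^2/4$. Repeatedly delete any cluster with fewer than $k/4$ points, and any point of $Y$ lying in fewer than $n/4$ clusters. There are at most $nM=n^2/k$ clusters, so the total size falls by at most $n^2/2$. We are left with a non-empty set $Y^*\subseteq Y$ and a family of clusters inside it. Each cluster has at least $k/4$ points, and each point of $Y^*$ lies in at least $n/4$ clusters.

\emph{Growth.} Let $q$ be a large absolute constant, to be chosen below. We construct sets $U_j\subseteq Y^*$, starting from a single point $U_0=\{y_0\}$. Call a cluster \emph{rich} if it contains at least $q$ points of $U_j$, and \emph{poor} otherwise. Suppose that the poor clusters of some $z_{j+1}\in Z$ contain at least $|U_j|/8$ points of $U_j$ in total. We then let $U_{j+1}$ be the union of the clusters of $z_{j+1}$ that meet $U_j$, so that
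\[ |U_{j+1}|\geq\frac{k}{32q}|U_j|\geq R|U_j|. \]
If there is no such element, we stop. The number $J$ of steps satisfies $J\leq\log n/\log R\leq\log R$.

Write $U=U_J$ and $a=|U|\leq n$, and let $Z_1$ be the set of $z\in Z$ that have a rich cluster at this final stage. By the stopping rule, there are at least $an/4-an/8=an/8$ pairs $(y,z)\in U\times Z_1$ with $y$ in a rich cluster of $z$. Call these pairs \emph{good}.

\emph{Coordinates.} Translate so that $y_0=0$. By \eqref{eq:relation}, each point of $U_{j+1}$ has the form $\gamma y+(1-\gamma)z_{j+1}$ with $y\in U_j$, and each point of $Z_1$ has the form $(x-\gamma y)/(1-\gamma)$ with distinct $x,y\in U$. In both cases $h(\gamma)\leq h_0$. Thus every point of $U\cup Z_1$ is a linear combination of $z_1,\dots,z_J$ with coefficients in $F$ of height at most $b$, where $h_0\leq b\ll Jh_0$.

Suppose that the generators satisfy a non-trivial linear relation with coefficients in $F$ of height at most $8b$. Use it to eliminate one generator; the new coefficients have height at most $19b$, and we replace $b$ by $19b$. After at most $J$ repetitions we have generators $\omega_1,\dots,\omega_d$ with no such relation, and
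\[ b\ll19^JJh_0\leq R^{O(1)}h_0. \]
For each $u\in U\cup Z_1$, fix $\tilde u\in F^d$ with entries of height at most $b$ and $u=\sum_i\tilde u_i\omega_i$. The map $u\mapsto\tilde u$ is injective. If $x,y\in U$ lie in a common cluster of $z\in Z_1$, then $\tilde x-\tilde z-\gamma(\tilde y-\tilde z)$ is a relation among the $\omega_i$. Its entries have height at most $4b+h_0+3\log2\leq8b$, so it vanishes. Hence, for every good pair $(y,z)$, the line in $\CC^d$ through $\tilde y$ and $\tilde z$ contains at least $q$ points of $\tilde U$.

\emph{Incidences.} We finish as in Beck's theorem \cite{Be}. Let $s=2^iq\leq a/q$ with $i\geq0$. There are $l\ll a^2/s^3+a/s$ lines containing between $s$ and $2s$ points of $\tilde U$. As $|Z_1|\leq n$, the number of good pairs on these lines is
\[ \ll s\bigl(n^{2/3}l^{2/3}+n+l\bigr)\ll an\Bigl(\frac1s+\frac sa+n^{-1/3}\Bigr). \]
The sum over $s$ is $O(an(1/q+n^{-1/3}\log n))$, which is at most $an/16$ when $q$ and $n$ are large. So at least $an/16$ good pairs lie on lines containing at least $\max(q,a/q)$ points of $\tilde U$. Counting pairs of points of $\tilde U$ shows that there are at most $2q^2$ such lines. One of them therefore contains $\tilde z$ for at least $n/(32q^2)$ elements $z\in Z_1$. Let $Z'$ be the set of these elements.

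Since the vectors $\tilde z$ with $z\in Z'$ are collinear, a ratio of differences in $Z'$ equals the corresponding ratio in any coordinate that is non-constant along the line. Its height is therefore $O(b)$.
\end{proof}

To pass from $Z'$ to the whole configuration, we use a simple case of Runge's method.

\begin{lemma}\label{lem:runge}
Let $p,u_1,\dots,u_s\in F$ be distinct, with $h(u_i)\leq b$ for all $i$, where $b\geq1$. If $u_1-p,\dots,u_s-p$ are multiplicatively dependent, then $h(p)\ll s^2b$.
\end{lemma}

\begin{proof}
Write $\prod_i(u_i-p)^{e_i}=1$ with integers $e_i$, labelled so that $|e_1|=\max_i|e_i|>0$. For every place $v$, put
\[ \beta_v=1_{v\mid\infty}+\sum_{i\geq2}\bigl|\log|u_i-u_1|_v\bigr|,\qquad\text{so that}\qquad\sum_vw_v\beta_v\ll sb. \]
Suppose that $\log|u_1-p|_v<-\beta_v$. For $i\geq2$, the triangle inequality shows that $\log|u_i-p|_v$ differs from $\log|u_i-u_1|_v$ by at most $1_{v\mid\infty}$. Hence $\bigl|\log|u_i-p|_v\bigr|\leq\beta_v$, and the multiplicative relation gives $\log|u_1-p|_v\geq-s\beta_v$. This last bound thus holds at every place. Summing it gives $h(1/(u_1-p))\ll s^2b$, and the lemma follows.
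\end{proof}

We now complete the proof of Proposition \ref{prop:lower}. Make an affine change of coordinate so that $0,1\in Z'$. By Lemma \ref{lem:line}, all elements of $Z'$ then have height at most $R^{O(1)}h_0$.

Let $y\in Y$. Since $|Z'|\gg kM$ and $k\geq R^{c_0}$, some class of $y$ contains $s=\lfloor R\rfloor+2$ elements $u_1,\dots,u_s$ of $Z'$. The numbers $u_i-y$ lie in a single coset of a group of rank at most $R$, so they are multiplicatively dependent. Lemma \ref{lem:runge} gives $h(y)\leq R^{O(1)}h_0$.

Now let $z\in Z$. Some class of $z$ contains $s$ elements of $Y$, and a second application of Lemma \ref{lem:runge} gives $h(z)\leq R^{O(1)}h_0$. Hence $H\leq R^{O(1)}h_0$. This proves Proposition \ref{prop:lower}, and with it Theorems \ref{thm:cosets}, \ref{thm:main} and \ref{thm:pinned}.

\section{Concluding Remarks}

Some loss in Theorem \ref{thm:main} is unavoidable, since $|A(A+A)|=o(|A|^2)$ for the set \eqref{ex:ap} by Erd\H{o}s's multiplication table theorem. We do not know whether the true loss is a power of $\log|A|$. Our exponent $2/3$ comes from the choice of parameters in Lemma \ref{lem:step}, and it would be interesting to find the best error terms in Theorem \ref{thm:cover} itself.

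A second question is how large $C$ may be. Theorem \ref{thm:main} gives $|C(A+A)|\geq|C||A|^{1-o(1)}$ as long as $\log|C|=o((\log|A|)^{3/2})$. Does this persist whenever $\log|C|\leq|A|^{o(1)}$?

Finally, Theorem \ref{thm:cover} holds in every abelian group, but our proof of Theorem \ref{thm:cosets} depends on the product formula. It therefore gives no information on whether $|A(A+A)|\geq|A|^{2-o(1)}$ for subsets of $\mathbb F_p$ whose size is a small power of $p$.

\end{document}
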